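\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Hb}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fP}{\mathfrak P}
\newcommand{\OP}{O_{\mathbb P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hf}{\frac12}

\title[Global well-posedness by transport noise for the inviscid PE]{Almost sure global well-posedness of the inviscid primitive equations with arbitrarily weak transport noise}
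\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the absence of noise, the three-dimensional inviscid primitive equations are ill-posed in Sobolev spaces and admit analytic solutions that blow up. We construct a divergence-free, spatially continuous Stratonovich transport noise for which they are globally well-posed with probability one. The result holds for every positive noise intensity, however small, and for every initial velocity in $H^r$, $r>2$. It extends to a larger class of data, with arbitrarily little horizontal regularity, which the flow preserves. The solution depends H\"older continuously on the data, is the limit of the viscous solutions on every bounded time interval, and dissipates energy anomalously. The noise is a lacunary series of random shear flows, and the proof homogenizes its scales one at a time.
\end{abstract}

\maketitle

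\section{Introduction}

This paper concerns the three-dimensional primitive equations (PE) with Stratonovich transport noise,
\begin{subequations}\label{PE}
\begin{align}
&dV+(V\cdot\nabla_hV+w\partial_zV+\nabla_hp-\nu\Delta V)\,dt
=\kappa\sum_{n\ge1}\sum_{i=1}^8a_n\big(\xi_{N_n,i}\cdot\nabla_hV+\nabla_h\tilde p_{n,i}\big)\circ dW^{n,i},\\
&\partial_zp=\partial_z\tilde p_{n,i}=0,\\
&\nabla_h\cdot V+\partial_zw=0,
\end{align}
\end{subequations}
and above all the inviscid case $\nu=0$. The unknowns are the horizontal velocity $V$, the vertical velocity $w$, the pressure $p$ and the turbulent pressures $\tilde p_{n,i}$. They depend on $(x,z)\in\T^2\times\T=\mathbb R^3/\mathbb Z^3$, and $\nabla_h$ is the gradient in $x$. We require
\begin{equation}\label{BC}
V\text{ even in }z,\qquad w\text{ odd in }z,
\end{equation}
which models impermeable walls at $z=0$ and $z=\hf$. The $W^{n,i}$ are independent Brownian motions and $\kappa>0$ is the noise intensity. For an integer $N\ge1$, the fields $\xi_{N,1},\dots,\xi_{N,8}$ are the shear flows
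\begin{equation}\label{shears}
\frac{l^\perp}{|l|}\cos(l\cdot x),\quad \frac{l^\perp}{|l|}\sin(l\cdot x),\qquad
l\in\cK_N:=2\pi N\{(1,0),(0,1),(1,1),(1,-1)\}.
\end{equation}
The amplitudes $a_n>0$ form an arbitrary summable sequence, fixed once and for all. The driving field $\kappa\sum a_n\xi_{N_n,i}W^{n,i}$ is therefore Gaussian, homogeneous, divergence-free and continuous, with supremum norm of order $\kappa$. Formally, the noise conserves the kinetic energy.

The PE describe oceanic and atmospheric flows in hydrostatic balance, and transport noise is a standard model for the effect of unresolved eddies on such flows. We show that a noise of this kind can replace viscosity altogether. In the statement, $\Hb^{\sigma,m}$ is the space of admissible velocities with $\sigma$ horizontal and $m$ vertical derivatives in $L^2$; see Section~\ref{sec:pre}.

\begin{theorem}\label{thm:intro}
There are integers $N_1<N_2<\cdots$ such that the following holds for every $\kappa>0$ and every $V_0\in\Hb^{\sigma,m}$ with $\sigma>0$ and $m\ge2$.
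\begin{itemize}
\item (Global well-posedness, Theorem~\ref{thm:global}.) With probability one, system \eqref{PE} with $\nu=0$ has a global solution. For each $m'<m$ it is continuous in time with values in $\Hb^{\sigma',m'}$ for some $\sigma'>0$. It is pathwise unique among solutions in $L^4_{\rm loc}([0,\infty);H^{s,1})$, $s>\hf$. On bounded sets of data it depends on $V_0$ H\"older continuously in $L^2$, in probability, with any exponent less than one.
\item (Inviscid limit, Theorems~\ref{thm:global} and~\ref{thm:anomalous}.) As $\nu\to0$, the viscous solutions $V^\nu$ converge to this solution in probability in $C([0,T];L^2)$, for every $T$. Unless $V_0$ depends on $z$ alone, the dissipation $2\nu\int_0^t\|\nabla V^\nu\|_{L^2}^2$ has an almost surely positive limit for every $t>0$.
\end{itemize}
\end{theorem}

A single noise thus works for all data, all intensities and all times. The class $\bigcup_{\sigma>0,\,m>2}\Hb^{\sigma,m}$ is invariant under the flow. It contains all admissible velocities in $H^r(\T^3)$, $r>2$, as well as velocities that jump across vertical planes.

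For the deterministic PE, global regularity was proved by Cao and Titi \cite{CT} with full viscosity and by Cao, Li and Titi \cite{CLT} with horizontal viscosity. The inviscid equations are locally well-posed for analytic data \cite{KTVZ}, and in two dimensions under a convexity condition \cite{Bre,MW}. They are ill-posed in Sobolev spaces \cite{Ren,ILT}, where the solution map fails to be H\"older continuous \cite{HKN}, and smooth solutions can blow up \cite{CINT,Wong}. The local theory has been extended to multiplicative noise \cite{HL1,HL2}. With transport noise, Sobolev solutions of the three-dimensional PE have been constructed in the presence of full, horizontal or fractional dissipation \cite{AHHS,Agr1,SS,HLL2}.

Our starting point is the work of Hu, Lin and Liu \cite{HLL}, which builds on \cite{BNSW,GHV}. They showed that an It\^o noise proportional to $|\nabla|^sV\,dW$, $\frac45<s\le1$, makes the inviscid PE locally well-posed in a Gevrey class. Their solutions are global with high probability when the intensity and the Gevrey radius are large, and they obtained a similar result for $s=0$ and analytic data. They asked whether some noise restores local well-posedness in Sobolev spaces. Theorem~\ref{thm:intro} answers this question globally in time, with probability one, and without any largeness assumption on the noise.

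For other three-dimensional fluid models, small-scale transport noise is known to prevent or delay blowup with high probability. We refer to \cite{FL,Agr2} for the Navier--Stokes equations, and to \cite{JR} for the Euler equations with strong pseudo-transport noise. In these results the noise is chosen according to the size of the data and the admissible probability of failure. Almost sure global solutions of the Euler equations have been obtained with a superlinear noise \cite{Bag}. For two-dimensional active scalars, rough Kraichnan noise yields uniqueness and anomalous dissipation \cite{CM,GLP,LT}. We know of no earlier almost sure global well-posedness result for the three-dimensional inviscid PE.

The proof runs as follows. On frequencies well below $N_{n+1}$, the scales $j>n$ of the noise act like a horizontal viscosity of size $\mu_n=\kappa^2\sum_{j>n}a_j^2$. This eddy viscosity effect is due to Galeati \cite{Gal} and Flandoli and Luo \cite{FL}; for its form on planar velocities see \cite{Luo}, and for its link with anomalous dissipation see \cite{Agr3,HPZZ}. Replacing these scales by the viscosity gives a system with finitely many scales. By adapting ideas of \cite{CT,CLT}, we show that it is globally regular no matter how small $\mu_n$ is. The bounds deteriorate as $n\to\infty$, but the viscosities are known before the frequencies are chosen.

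The main step is to show that inserting the next scale changes the solution by a negative power of $N_{n+1}$, in a norm that controls the nonlinearity with room to spare. The weak convergence provided by the usual scaling limits would not suffice. The failure probabilities can then be made summable, which gives a limit with probability one. Homogenizing infinitely many scales in succession is an idea of Armstrong and Vicol \cite{AV}, who used it for a passive scalar. For uniqueness we use the dissipation that the noise creates in a weak norm of the difference, in the spirit of \cite{CM}.

Section~\ref{sec:pre} fixes the notation and computes the action of the noise. Section~\ref{sec:finite} treats finitely many scales, Section~\ref{sec:step} adds one scale, and Section~\ref{sec:infinite} proves Theorem~\ref{thm:intro}. Section~\ref{sec:conclusion} lists what remains open, and the nonlinear estimates are proved in the appendix.

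\section{Preliminaries}\label{sec:pre}

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the $L^2$ norm and inner product, and $\la v\ra=(1+|v|^2)^{1/2}$ for a vector $v$. The Fourier variable is $\zeta=(k,\eta)\in2\pi\mathbb Z^2\times2\pi\mathbb Z$. The space $H^{s,m}$ has the norm
\[
\|f\|_{s,m}^2=\sum_{k,\eta}\la k\ra^{2s}\la\eta\ra^{2m}|\hat f(k,\eta)|^2 ,
\]
while $H^j$ is the usual Sobolev space. For functions of time we use
\[
\|f\|_{\cE_T^{s,m}}^2=\sup_{t\le T}\|f\|_{s,m}^2+\int_0^T\|f\|_{s+1,m}^2\,dt,\qquad
\|f\|_{\cY_T^{s,m}}=\sup_{t\le T}\|f\|_{s,m}+\Big(\int_0^T\|f\|_{s+\hf,m}^4\,dt\Big)^{1/4},
\]
and we put $\cY^{s,m}_T=C([0,T];H^{s,m})\cap L^4(0,T;H^{s+1/2,m})$. By H\"older's inequality, $\|f\|_{\cY_T^{s,m}}\le2\|f\|_{\cE_T^{s,m}}$, and all these norms obey the usual interpolation inequalities in $(s,m)$.

Let $\bar f=\int_0^1f\,dz$ and $\tilde f=f-\bar f$ be the barotropic and baroclinic parts of $f$. Define
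\[
H=\Big\{f\in L^2(\T^3;\mathbb R^2):\ f\text{ is even in }z,\ \int f=0,\ \nabla_h\cdot\bar f=0\Big\},
\]
and let $\Hb^{s,m}=H\cap H^{s,m}$ and $\Hb^j=H\cap H^j$. On even fields of zero mean, the orthogonal projection $\cP$ onto $H$ leaves $\tilde f$ unchanged and applies the planar Leray projection to $\bar f$. For $u\in H$, set
\[
w(u)=-\int_0^z\nabla_h\cdot u\,dz',\qquad Q(u,v)=u\cdot\nabla_hv+w(u)\partial_zv .
\]
Since $(u,w(u))$ is divergence-free, $\la Q(u,v),v\ra=0$. The following bounds are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:Q}
Let $\hf<s<1$, $0<\sigma\le1$, $m\ge1$ and $j\ge1$. For $u\in H$,
\begin{align}
|\la Q(u,v),\varphi\ra|&\le C\|v\|_{\hf,1}\big(\|u\|_{1,0}\|\varphi\|_{\hf,0}+\|u\|_{\hf,0}\|\varphi\|_{1,0}\big),\label{Q1}\\
|\la Q(u,v),\varphi\ra|&\le C\|u\|_{\hf,0}\big(\|v\|_{1,1}\|\varphi\|_{\hf,0}+\|v\|_{\hf,1}\|\varphi\|_{1,0}\big),\label{Q2}\\
\|Q(u,v)\|_{2s-2,0}&\le C\|u\|_{s,0}\|v\|_{s,1},\label{Q3}\\
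\|Q(u,u)\|_{\sigma-1,1}&\le C\|u\|_{\hf,2}\|u\|_{\sigma+\hf,1},\label{Q4}\\
|\la Q(u,u),\la\partial_z\ra^{2m}u\ra|&\le C\|u\|_{\hf,1}\|u\|_{\hf,m}\|u\|_{1,m},\label{Q5}\\
\|Q(u,u)\|_{H^{j-1}}&\le C\big(\|u\|_{\frac32,1}+\|u\|_{\hf,2}\big)\|u\|_{H^{j+1/2}},\label{Q6}
\end{align}
where $\la\partial_z\ra$ is the multiplier with symbol $\la\eta\ra$.
\end{lemma}

We turn to the noise. Define
\[
G_{N,i}=\cP(\xi_{N,i}\cdot\nabla_h),\qquad S_N=\hf\sum_{i=1}^8G_{N,i}^2,\qquad
\cA f=\Delta_h\tilde f+\frac14\Delta_h\bar f .
\]
The $G_{N,i}$ are skew-symmetric on $H$ and commute with $\partial_z$, and $-\la\cA f,f\ra\ge\frac14\|\nabla_hf\|^2$. A \emph{weight} is a Fourier multiplier $\lambda(k,\eta)\ge0$ of polynomial growth that is even in $k$ and in $\eta$. The contribution of one scale of the noise to It\^o's formula for $\la f,\lambda f\ra$ is
\[
I_N(\lambda,f)=2\la S_Nf,\lambda f\ra+\sum_{i=1}^8\|\lambda^{1/2}G_{N,i}f\|^2 .
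\]

\begin{lemma}\label{lem:noise}
There are numbers $0\le r_l(k,\eta)\le\hf\min(|k|^2,|k+l|^2)$ such that, for smooth $f\in H$,
\begin{align}
\sum_i\|\lambda^{1/2}G_{N,i}f\|^2&=\sum_{k,\eta}\sum_{l\in\pm\cK_N}r_l(k,\eta)\,\lambda(k+l,\eta)\,|\hat f(k,\eta)|^2,\label{gain}\\
I_N(\lambda,f)&=\sum_{k,\eta}\sum_{l\in\pm\cK_N}r_l(k,\eta)\big[\lambda(k+l,\eta)-\lambda(k,\eta)\big]|\hat f(k,\eta)|^2.\label{jump}
\end{align}
On $H$, the operator $S_N$ is a nonpositive scalar Fourier multiplier, and the symbols satisfy
\begin{equation}\label{eddy}
|S_N-\cA|(k,\eta)\le C|k|^2\min(1,|k|/N).
\end{equation}
\end{lemma}

\begin{proof}
Let $e_l=l^\perp/|l|$, and let $G,G'$ be the two operators associated with $l\in\cK_N$ in \eqref{shears}. Then $G\pm iG'=\cP(e^{\pm il\cdot x}e_l\cdot\nabla_h)$. This operator moves the mode $(k,\eta)$ to $(k\pm l,\eta)$ and multiplies it by $ie_l\cdot k$. If $\eta=0$, it also projects $\hat f(k,0)$, which is parallel to $k^\perp$, onto the direction $(k\pm l)^\perp$. The parallelogram law gives \eqref{gain} with
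\[
r_l=\tfrac12(e_l\cdot k)^2\quad(\eta\ne0),\qquad r_l=\tfrac12(e_l\cdot k)^2\cos^2\angle(k,k+l)\quad(\eta=0).
\]
The bound on $r_l$ follows from $e_l\cdot k=e_l\cdot(k+l)$. Since $S_N$ is symmetric and $2\la S_Nf,f\ra=-\sum_i\|G_{N,i}f\|^2$, it is the multiplier $-\hf\sum_{l\in\pm\cK_N}r_l$. This proves \eqref{jump}.

The four directions in $\cK_N$ are spaced by $\pi/4$. Hence the angles $\varphi_l=\angle(k,l)$ satisfy $\sum_{l\in\cK_N}\sin^2\varphi_l=2$ and $\sum_{l\in\cK_N}\sin^2\varphi_l\cos^2\varphi_l=\hf$. Together with $|\cos^2\angle(k,k+l)-\cos^2\varphi_l|\le\min(1,4|k|/|l|)$, these identities give \eqref{eddy}.
\end{proof}

For $s,\varepsilon>0$ we have $\la k+l\ra^{2s}-\la k\ra^{2s}\le\varepsilon\la k\ra^{2s}+C_{\varepsilon,s}|l|^{2s}$. Therefore \eqref{jump} implies
\begin{equation}\label{rough}
I_N\big(\la k\ra^{2s}\la\eta\ra^{2m},f\big)\le\varepsilon\|f\|_{s+1,m}^2+C_{\varepsilon,s}N^{2s}\|f\|_{1,m}^2 .
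\end{equation}

We work on a filtered probability space satisfying the usual conditions. Put $\alpha_n=\kappa a_n$. As is customary for rough transport noise, \eqref{PE} is understood in its projected It\^o form
\begin{equation}\label{ito}
dV+\cP Q(V,V)\,dt=\Big(\nu\Delta+\sum_{n\ge1}\alpha_n^2S_{N_n}\Big)V\,dt+\sum_{n\ge1}\sum_{i=1}^8\alpha_nG_{N_n,i}V\,dW^{n,i},\qquad V(0)=V_0 .
\end{equation}
Initial data are deterministic unless stated otherwise.

\begin{definition}\label{def}
Let $\tau$ be a bounded stopping time. A \emph{solution on $[0,\tau]$} is a continuous adapted $H^{-2}$-valued process that belongs almost surely to $L^4(0,\tau;\Hb^{s,1})$, for some fixed $s\in(\hf,1)$, and satisfies \eqref{ito} in $H^{-2}$. It is \emph{global} if this holds for every deterministic $\tau$.
\end{definition}

Every term in \eqref{ito} makes sense for such a process. Indeed, $Q(V,V)\in L^2_tH^{-1}$ by \eqref{Q3}, and $S_N:H\to H^{-2}$ and $G_{N,i}:H\to H^{-1}$ are bounded uniformly in $N$. No energy inequality is part of the definition.

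Most of our estimates hold in probability. If a random variable $X\ge0$ and a number $\rho>0$ depend on parameters, we write $X=\OP(\rho)$ when $\Pb(X>L\rho)\to0$ as $L\to\infty$, uniformly in the parameters. Such bounds can be added and multiplied. The letter $M$ always denotes a continuous local martingale starting from zero, which may change from line to line. We use the following version of the stochastic Gronwall lemma (cf.\ \cite{Sch}).

\begin{lemma}\label{lem:gronwall}
Let $\tau$ be a bounded stopping time. Let $X,D,\mathsf a,\mathsf b$ be nonnegative progressively measurable processes, with $X$ continuous and the others integrable in time, such that $dX+D\,dt\le(\mathsf aX+\mathsf b)\,dt+dM$ on $[0,\tau]$. Then, for all $L,x,y>0$,
\[
\Pb\Big(\sup_{t\le\tau}X+\int_0^\tau D>x\Big)\le\Pb\Big(\int_0^\tau\mathsf a>L\ \text{ or }\ X_0+\int_0^\tau\mathsf b>y\Big)+\frac{2e^Ly}{x}.
\]
In particular, if $\int\mathsf a=\OP(1)$ and $X_0+\int\mathsf b=\OP(\rho)$, then $\sup X+\int D=\OP(\rho)$.
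\end{lemma}

\begin{proof}
Let $E_t=\exp(-\int_0^t\mathsf a)$. Then $Y_t:=E_tX_t+\int_0^tED\le X_0+\int_0^t\mathsf b+\int_0^tE\,dM$. Stop as soon as $\int\mathsf a$ exceeds $L$ or $X_0+\int\mathsf b$ exceeds $y$. The stopped process $y+\int E\,dM$ is a nonnegative local martingale, and it dominates the stopped $Y$ on $\{X_0\le y\}$. It exceeds $x/(2e^L)$ with probability at most $2e^Ly/x$. If neither threshold is exceeded by time $\tau$, then $\sup X+\int D\le2e^L\sup Y$.
\end{proof}

By monotone convergence, the lemma also applies on intervals $[0,\tau)$ that are exhausted by stopping times.

\section{Finitely many scales}\label{sec:finite}

Fix $n\ge0$ and $N_1<\dots<N_n$, with the convention $N_0=1$. We keep the first $n$ scales of the noise and replace the others by their eddy viscosity:
\begin{equation}\label{En}
dV+\cP Q(V,V)\,dt=\cL_nV\,dt+\sum_{j\le n}\sum_i\alpha_jG_{N_j,i}V\,dW^{j,i},\qquad V(0)=V_0,
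\end{equation}
where
\[
\cL_n=\nu\Delta+\mu_n\cA+\sum_{j\le n}\alpha_j^2S_{N_j},\qquad \mu_n=\sum_{j>n}\alpha_j^2>0 .
\]
We also fix $\sigma\in(0,1]$, $m\ge2$ and $R\ge1$, and let $T=R$. The parameters $(\kappa,\nu,V_0)$ range over the set $\fP=\fP(\sigma,m,R)$ defined by
\[
R^{-1}\le\kappa\le R,\qquad0<\nu\le1,\qquad V_0\in H\cap C^\infty,\qquad\|V_0\|_{\sigma,m}\le R .
\]
The assumptions $\nu>0$ and $V_0\in C^\infty$ serve only to make solutions smooth. Outside Lemma~\ref{lem:local}, all constants and all $\OP$ bounds are uniform over $\fP$.

For a weight $\lambda$, It\^o's formula gives
\begin{equation}\label{weighted}
d\la V,\lambda V\ra=\Big(2\la(\nu\Delta+\mu_n\cA)V-Q(V,V),\lambda V\ra+\sum_{j\le n}\alpha_j^2I_{N_j}(\lambda,V)\Big)dt+dM .
\end{equation}
If $\lambda$ does not depend on $k$, both $I_{N_j}$ and $M$ vanish. In particular,
\begin{equation}\label{energy}
\|V(t)\|^2+\int_0^t\Big(2\nu\|\nabla V\|^2+\frac{\mu_n}2\|\nabla_hV\|^2\Big)dt'\le\|V_0\|^2 .
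\end{equation}

\subsection{Local existence}

\begin{lemma}\label{lem:local}
For parameters in $\fP$, equation \eqref{En} has a unique maximal solution on a random interval $[0,\tau^*)$ that is continuous with values in every $\Hb^j$. Almost surely on $\{\tau^*<\infty\}$,
\begin{equation}\label{criterion}
\int_0^{\tau^*}\big(\|V\|_{\frac32,1}^4+\|V\|_{\hf,2}^4\big)dt=\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $j\ge3$ and consider the Gelfand triple $\Hb^{j+1}\subset\Hb^j\subset\Hb^{j-1}$. As in \eqref{rough}, we have $I_N(\la\zeta\ra^{2j},f)\le\varepsilon\|f\|_{H^{j+1}}^2+C\|f\|_{H^1}^2$. Since $\nu>0$, the linear part of \eqref{En} is coercive. The bilinear map $\cP Q:\Hb^j\times\Hb^j\to\Hb^{j-1}$ is bounded. After composition with the radial retraction onto a ball of $\Hb^j$, the nonlinearity is bounded and globally Lipschitz from $\Hb^j$ to $\Hb^{j-1}$. The truncated equation is then hemicontinuous, weakly monotone, coercive and of linear growth, so it has a unique global solution by \cite[Theorem 4.2.4]{PR}. Letting the radius tend to infinity gives a maximal solution, whose $H^j$ norm is unbounded if its lifespan is finite.

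By \eqref{weighted}, \eqref{Q6} and interpolation,
\[
d\|V\|_{H^j}^2\le C_{\nu,j}\big(1+\|V\|_{\frac32,1}^4+\|V\|_{\hf,2}^4\big)\|V\|_{H^j}^2\,dt+dM .
\]
Lemma~\ref{lem:gronwall} now yields \eqref{criterion} for each $j$. The integrand in \eqref{criterion} is controlled by the $H^3$ norm, so the lifespan does not depend on $j$.
\end{proof}

The same argument gives smooth solutions of the linear equation obtained by replacing $\cP Q(V,V)$ with a given adapted process that is continuous in every $\Hb^j$. The next lemma shows that one norm controls all the others, and it records the dependence on the highest frequency.

\begin{lemma}\label{lem:conditional}
Let $\tau\le T\wedge\tau^*$ be a stopping time such that $\int_0^\tau\|V\|_{\hf,1}^4\,dt=\OP(1)$. Then
\[
\|V\|_{\cE_\tau^{0,m}}=\OP(1),\qquad\|V\|_{\cE_\tau^{\sigma,1}}=\OP(N_n^\sigma),\qquad\sup_{t<\tau}t\|V(t)\|_{1,1}^2=\OP(N_n^2).
\]
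If the hypothesis holds uniformly in $N_n$, so do the conclusions.
\end{lemma}

\begin{proof}
The constants below do not depend on $N_1,\dots,N_n$. Take $\lambda=\la\eta\ra^{2m}$ in \eqref{weighted}. By \eqref{Q5}, the nonlinear term is at most $C\|V\|_{\hf,1}\|V\|_{0,m}^{1/2}\|V\|_{1,m}^{3/2}$. Hence
\[
\frac d{dt}\|V\|_{0,m}^2+c\|V\|_{1,m}^2\le C\big(1+\|V\|_{\hf,1}^4\big)\|V\|_{0,m}^2 ,
\]
which gives the first bound. Since $m\ge2$, it follows that $\int_0^\tau(\|V\|_{\hf,2}^4+\|V\|_{1,1}^2)\,dt=\OP(1)$.

Next take $\lambda=\la k\ra^{2s}\la\eta\ra^2$ with $0<s\le1$. By \eqref{Q4}, the nonlinear term is at most $C\|V\|_{\hf,2}\|V\|_{s,1}^{1/2}\|V\|_{s+1,1}^{3/2}$. Using \eqref{rough}, we obtain
\[
d\|V\|_{s,1}^2+c\|V\|_{s+1,1}^2\,dt\le C\big(1+\|V\|_{\hf,2}^4\big)\|V\|_{s,1}^2\,dt+CN_n^{2s}\|V\|_{1,1}^2\,dt+dM .
\]
Apply Lemma~\ref{lem:gronwall} to $\|V\|_{\sigma,1}^2$ and to $t\|V\|_{1,1}^2$.
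\end{proof}

\subsection{Global existence}
In this subsection, constants may depend on $N_1,\dots,N_n$. The splitting used below comes from \cite{CT}. The growth rate $\sqrt q$ of the $L^q$ norms, and its use in a logarithmic estimate, come from \cite{CLT}. We give a full proof because \eqref{En} has turbulent pressures and two different horizontal viscosities.

\begin{lemma}\label{lem:apriori}
Let $V$ be a smooth solution of \eqref{En} on $[0,\tau^*)$ whose initial value, possibly random, satisfies $\|V_0\|_{1,1}\le L_0$. Then $\|V\|_{\cE^{0,1}_{T\wedge\tau^*}}=\OP(1)$, uniformly in such $V_0$, in $\nu\in(0,1]$ and in $\kappa\in[R^{-1},R]$.
\end{lemma}

\begin{proof}
Suprema and integrals in time are taken over $[0,T\wedge\tau^*)$. Write $\mu=\mu_n$, relabel the finitely many fields $\alpha_j\xi_{N_j,i}$ as $\xi_i$, and put $B_i=\xi_i\cdot\nabla_h$. We shall often use two facts: $\|f\|_{L^4}^2\le C\|f\|\|f\|_{H^1}$ on $\T^2$, and $|\nabla_h\|u\|_{L^2_z}|\le\|\nabla_hu\|_{L^2_z}$.

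\emph{Step 1: the baroclinic part.} Let $F=\nabla_h\cdot\overline{\tilde V\otimes\tilde V}$. Then $\overline{Q(V,V)}=\bar V\cdot\nabla_h\bar V+F$, and
\[
d\tilde V+\big(Q(V,\tilde V)+\tilde V\cdot\nabla_h\bar V-F\big)dt=(\nu\Delta+\mu\Delta_h)\tilde V\,dt+\sum_iB_i\tilde V\circ dW^i .
\]
Set $f=\big\||\tilde V|^2\big\|_{L^2_z}$, $g=\|\tilde V\|_{L^2_z}$ and $D=\big\||\tilde V||\nabla_h\tilde V|\big\|$. We have
\[
\|f\|^2=\|\tilde V\|_{L^4}^4,\qquad\|\nabla_hf\|+\|F\|\le CD,\qquad\overline{|\tilde V|^3}\le fg .
\]
Divergence-free transport does not affect the $L^4$ norm, so
\begin{align*}
\frac14\frac d{dt}\|f\|^2+\mu D^2&\le\|\nabla_h\bar V\|\|f\|_{L^4}^2+CD\|f\|_{L^4}\|g\|_{L^4}\\
&\le\frac\mu2D^2+C\big(1+\|\nabla_h\bar V\|^2+\|g\|_{L^4}^4\big)\|f\|^2 .
\end{align*}
Since $\|g\|_{L^4}^4\le C\|V\|^2\|V\|_{1,0}^2$, the energy bound \eqref{energy} and Gronwall's inequality give $\int\|F\|^2\,dt\le C$.

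\emph{Step 2: the barotropic part.} Take $\lambda=|k|^2\mathbf 1_{\eta=0}$ in \eqref{weighted}. In two dimensions $\la\bar V\cdot\nabla_h\bar V,\Delta_h\bar V\ra=0$. Estimating the noise as in \eqref{rough}, we get
\[
d\|\nabla_h\bar V\|^2+c\|\Delta_h\bar V\|^2dt\le C\big(\|\nabla_h\bar V\|^2+\|F\|^2\big)dt+dM .
\]
Hence
\begin{equation}\label{barotropic}
\sup\|\bar V\|_{H^1}^2+\int\|\bar V\|_{H^2}^2\,dt=\OP(1).
\end{equation}

\emph{Step 3: the $L^q$ norms.} Rewrite \eqref{En} as
\[
dV+Q(V,V)\,dt=\Big(\nu\Delta+\mu\Delta_h+\hf\sum_iB_i^2\Big)V\,dt+h\,dt+\sum_i(B_iV+h_i)\,dW^i ,
\]
where $h$ and $h_i$ are the following functions of $(t,x)$ alone:
\begin{gather*}
h=(1-\cP)(\bar V\cdot\nabla_h\bar V+F)-\frac34\mu\Delta_h\bar V+\hf\sum_i\big((\cP B_i)^2-B_i^2\big)\bar V,\\
h_i=(\cP-1)(\xi_i\cdot\nabla_h\bar V)=(\cP-1)(\bar V\cdot\nabla_h\xi_i).
\end{gather*}
The last equality holds because the two products have the same divergence. It shows that $\|h_i\|_{H^2}\le C\|\bar V\|_{H^2}$. Put $h'=h-\sum_iB_ih_i$ and $\mathsf b=\|h'\|^2+\sum_i\|h_i\|_{L^\infty}^2$. By Step 1 and \eqref{barotropic}, $\int\mathsf b\,dt=\OP(1)$.

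For $q\ge4$, let $\phi(v)=\la v\ra^q$, $y_q=\|\la V\ra\|_{L^q}$ and $f_q=\|\la V\ra^{q/2}\|_{L^2_z}$, so that $\|f_q\|^2=y_q^q$. The Hessian of $\phi$ satisfies
\[
q(q-1)\la v\ra^{q-4}(v\cdot e)^2\le\phi''(v)(e,e)\le q^2\la v\ra^{q-2}|e|^2 .
\]
Apply It\^o's formula to $\int\phi(V)$. The terms quadratic in $B_i$ cancel, and the cross terms are $\int\phi''(V)(B_iV,h_i)=-\int\phi'(V)\cdot B_ih_i$. By the lower bound on $\phi''$, the horizontal viscosity dissipates at least $3\mu\|\nabla_hf_q\|^2$. Since $\overline{\la V\ra^{q-1}}\le f_q^{2-2/q}$, we find
\[
dy_q^q+3\mu\|\nabla_hf_q\|^2dt\le\Big(q\|h'\|\,\|f_q^{2-2/q}\|+q^2\mathsf b\,y_q^{q-2}\Big)dt+dM .
\]
Interpolation between $L^2(\T^2)$ and $L^4(\T^2)$ gives, with $C$ independent of $q$,
\[
\|f_q^{2-2/q}\|\le C\|f_q\|\|f_q\|_{H^1}^{1-2/q}\le C\|f_q\|^{1-2/q}\|f_q\|_{H^1}.
\]
Thus $dy_q^q\le(\mu y_q^q+Cq^2\mathsf b\,y_q^{q-2})\,dt+dM$. The function $t\mapsto t^{2/q}$ is concave and $y_q\ge1$, so
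\[
dy_q^2\le(\mu y_q^2+Cq\,\mathsf b)\,dt+dM .
\]
The embedding $H^1(\T^2)\subset L^q$ has norm at most $C\sqrt q$, whence $y_q(0)^2\le Cq$. Lemma~\ref{lem:gronwall} yields
\begin{equation}\label{Lq}
\sup y_q^2=\OP(q),\qquad\text{uniformly in }q\ge4 .
\end{equation}

\emph{Step 4: the vertical derivative.} The field $\omega=\partial_zV$ satisfies
\[
d\omega+\big(Q(V,\omega)+\omega\cdot\nabla_hV-(\nabla_h\cdot V)\omega\big)dt=(\nu\Delta+\mu\Delta_h)\omega\,dt+\sum_iB_i\omega\circ dW^i .
\]
For $p\ge4$ let $v_p=\sup_z\|V(\cdot,z)\|_{L^p(\T^2)}$. Integrating by parts in $x$ and interpolating, we obtain
\[
\hf\frac d{dt}\|\omega\|^2+\mu\|\nabla_h\omega\|^2\le C\int|V||\omega||\nabla_h\omega|\le Cv_p\|\omega\|^{1-2/p}\|\omega\|_{1,0}^{1+2/p}.
\]
Therefore, with $C$ independent of $p$,
\begin{equation}\label{omega}
\frac d{dt}\|\omega\|^2+\mu\|\omega\|_{1,0}^2\le C\big(1+v_p^{2p/(p-2)}\big)\|\omega\|^2 .
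\end{equation}
The fundamental theorem of calculus in $z$ gives
\[
v_p^p\le\int|V|^p+p\int|V|^{p-1}|\omega|\le y_{2p}^p(1+p\|\omega\|).
\]
With $Y=e+\|\omega\|^2$ and $K_p=1+p^{-1}\sup y_{2p}^2$, it follows that $v_p^2\le CpK_pY^{1/p}$. Thus \eqref{omega} implies
\[
\frac d{dt}\log Y\le CpK_p^2\qquad\text{as long as }\log Y\le p .
\]
Consequently $\log Y$ needs a time at least $cK_p^{-2}$ to pass from $p/2$ to $p$.

Fix $j_0\ge2$ with $\log Y(0)\le2^{j_0}$. If $\log Y$ reaches $2^{j_0+J}$, then $\sum_{j=j_0+1}^{j_0+J}K_{2^j}^{-2}\le T/c$. Given $\varepsilon>0$, \eqref{Lq} provides $L$ such that $\Pb(K_p>L)\le\varepsilon$ for all $p$. By Markov's inequality, with probability at least $1-2\varepsilon$, at least half of these $J$ variables are at most $L$. The sum is then at least $J/(2L^2)$, which exceeds $T/c$ for large $J$. This proves $\sup Y=\OP(1)$. Finally, \eqref{omega} with $p=4$ gives $\int\|\omega\|_{1,0}^2\,dt=\OP(1)$, and \eqref{energy} completes the proof.
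\end{proof}

\begin{proposition}\label{prop:finite}
For parameters in $\fP$, equation \eqref{En} has a unique global smooth solution $V^n$, and
\[
\|V^n\|_{\cE_T^{0,m}}+\|V^n\|_{\cE_T^{\sigma,1}}=\OP(1).
\]
\end{proposition}

\begin{proof}
For one fixed smooth datum, apply Lemma~\ref{lem:apriori} and then Lemma~\ref{lem:conditional} with $\sigma=1$ and $R$ arbitrarily large. The integral in \eqref{criterion} is then finite on bounded time intervals, so $\tau^*=\infty$.

For the uniform bound, we use the smoothing effect on a short initial interval. Let $\tau_0$ be the first time at which $\int_0^t\|V\|_{\hf,1}^4$ reaches $1$, or $T$ if that comes first. By Lemma~\ref{lem:conditional}, $\|V\|_{\cY_{\tau_0}^{\sigma,1}}=\OP(1)$. Interpolating $H^{1/2,1}$ between $H^{0,1}$ and $H^{\sigma+1/2,1}$, we get
\[
\int_0^{t\wedge\tau_0}\|V\|_{\hf,1}^4\,dt'\le t^{2\sigma/(1+2\sigma)}\|V\|_{\cY_{\tau_0}^{\sigma,1}}^4 .
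\]
Given $\varepsilon>0$, we can therefore choose $t_0\in(0,T)$ with $\Pb(\tau_0\le t_0)\le\varepsilon$ throughout $\fP$. By the third bound in Lemma~\ref{lem:conditional}, there is $L_0$ such that the event $E=\{\tau_0>t_0,\ \|V(t_0)\|_{1,1}\le L_0\}$ has probability at least $1-2\varepsilon$. This event is determined at time $t_0$, so Lemma~\ref{lem:apriori} applies to $\mathbf 1_EV(t_0+\cdot)$. As $\varepsilon$ is arbitrary, $\int_0^T\|V\|_{\hf,1}^4\,dt=\OP(1)$. Lemma~\ref{lem:conditional} concludes the proof.
\end{proof}

\section{Adding one scale}\label{sec:step}

We now compare $V^n$ and $V^{n+1}$, with the same parameters and the same Brownian motions, when $N_{n+1}$ is large. For $1<m'<m$, put
\begin{equation}\label{indices}
\theta=\frac{m-m'}{4m},\qquad\sigma'=\theta\sigma .
\end{equation}
Since $m'=(1-4\theta)m$, interpolation gives
\begin{equation}\label{three}
\|f\|_{\cY_T^{\sigma',m'}}\le C\|f\|_{\cY_T^{0,0}}^{3\theta}\|f\|_{\cY_T^{\sigma,1}}^{\theta}\|f\|_{\cY_T^{0,m}}^{1-4\theta}.
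\end{equation}

\begin{proposition}\label{prop:step}
Fix $n\ge0$ and $N_1,\dots,N_n$. As $N_{n+1}\to\infty$,
\[
\|V^{n+1}-V^n\|_{\cY_T^{\sigma',m'}}\longrightarrow0
\]
in probability, uniformly over $\fP(\sigma,m,R)$.
\end{proposition}

\begin{proof}
Write $V=V^n$, $U=V^{n+1}$, $N=N_{n+1}>N_n$, $\alpha=\alpha_{n+1}$ and $\mu=\mu_{n+1}$. Note that $V$, $\alpha$ and $\mu$ do not depend on $N$. All constants and $\OP$ bounds in this proof are uniform in $N$ as well as over $\fP$. Let $Z$ solve the linear equation
\[
dZ+\cP Q(V,V)\,dt=\cL_{n+1}Z\,dt+\sum_{j\le n+1}\sum_i\alpha_jG_{N_j,i}Z\,dW^{j,i},\qquad Z(0)=V_0 .
\]
We split $U-V=\chi+\rho$ into the corrector $\chi=Z-V$ and the remainder $\rho=U-Z$.

\emph{Step 1: the corrector.} Since $\cL_{n+1}-\cL_n=\alpha^2(S_N-\cA)$, we have $\chi(0)=0$ and
\[
d\chi=\big(\cL_{n+1}\chi+\alpha^2(S_N-\cA)V\big)dt+\sum_{j\le n}\sum_i\alpha_jG_{N_j,i}\chi\,dW^{j,i}+\alpha\sum_iG_{N,i}Z\,dW^{n+1,i}.
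\]
For a weight $\lambda$, it follows that
\begin{equation}\label{chi}
d\la\chi,\lambda\chi\ra=\Big(2\la(\nu\Delta+\mu\cA)\chi,\lambda\chi\ra+\sum_{j\le n}\alpha_j^2I_{N_j}(\lambda,\chi)+\alpha^2J\Big)dt+dM,
\end{equation}
where
\[
J=2\la(S_N-\cA)V,\lambda\chi\ra+2\la S_N\chi,\lambda\chi\ra+\sum_i\|\lambda^{1/2}G_{N,i}Z\|^2 .
\]

First take $\lambda=\la\eta\ra^2$ and let $X=\|\chi\|_{0,1}^2$. Then $I_{N_j}=0$, and the terms of $J$ that are quadratic in $\chi$ cancel. Thus $J\le C\|V\|_{1,1}(\|V\|_{1,1}+\|\chi\|_{1,1})$, and
\begin{equation}\label{X}
dX+c\|\chi\|_{1,1}^2\,dt\le C\big(X+\|V\|_{1,1}^2\big)dt+dM .
\end{equation}
By skew-symmetry, the martingale here is $dM=2\alpha\sum_i\la G_{N,i}V,\lambda\chi\ra\,dW^{n+1,i}$. Its quadratic variation satisfies $d[M]\le C\|V\|_{1,1}^2X\,dt$. Proposition~\ref{prop:finite} and Lemma~\ref{lem:gronwall} give
\begin{equation}\label{chi1}
\|\chi\|_{\cE_T^{0,1}}=\OP(1).
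\end{equation}

Next take $\lambda=\la k\ra^{-2}\la\eta\ra^2$. For $j\le n$, \eqref{jump} gives
\[
I_{N_j}(\lambda,\chi)\le C\|\chi\|_{-\hf,1}^2\le\varepsilon\|\chi\|_{0,1}^2+C_\varepsilon\|\chi\|_{-1,1}^2 .
\]
For $l\in\pm\cK_N$ we have $\max(|k|,|k+l|)\ge|l|/2$. The bound on $r_l$ therefore implies $r_l\la k+l\ra^{-2}\le C|k|^2N^{-2}$. Using \eqref{gain}, \eqref{eddy} and $S_N\le0$, we get
\[
J\le CN^{-1}\|V\|_{1,1}\|\chi\|_{0,1}+CN^{-2}\|Z\|_{1,1}^2 .
\]
The viscous term in \eqref{chi} is at most $-\frac\mu2(X-\|\chi\|_{-1,1}^2)$. Hence
\[
d\|\chi\|_{-1,1}^2+cX\,dt\le C\|\chi\|_{-1,1}^2\,dt+CN^{-2}\big(\|V\|_{1,1}^2+\|\chi\|_{1,1}^2\big)dt+dM .
\]
By \eqref{chi1} and Lemma~\ref{lem:gronwall},
\begin{equation}\label{chi2}
\int_0^TX\,dt=\OP(N^{-2}).
\end{equation}

To make this smallness uniform in time, we square $X$. From \eqref{X} and the bound on $d[M]$,
\[
dX^2+cX\|\chi\|_{1,1}^2\,dt\le C\big(X^2+\|V\|_{1,1}^2X\big)dt+dM .
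\]
Since $\|V\|_{1,1}\le\|V\|_{\sigma,1}^\sigma\|V\|_{\sigma+1,1}^{1-\sigma}$, H\"older's inequality, \eqref{chi1} and \eqref{chi2} give
\[
\int_0^T\|V\|_{1,1}^2X\,dt\le\|V\|_{\cE_T^{\sigma,1}}^2\big(\sup X\big)^{1-\sigma}\Big(\int_0^TX\,dt\Big)^\sigma=\OP(N^{-2\sigma}).
\]
Moreover $\|\chi\|_{\hf,1}^4\le X\|\chi\|_{1,1}^2$. Lemma~\ref{lem:gronwall} therefore yields
\begin{equation}\label{chi3}
\|\chi\|_{\cY_T^{0,1}}=\OP(N^{-\sigma/2}).
\end{equation}

\emph{Step 2: the remainder.} We have $\rho(0)=0$ and
\[
d\rho+\cP\big(Q(U,\rho)+Q(\rho,Z)+Q(Z,\chi)+Q(\chi,V)\big)dt=\cL_{n+1}\rho\,dt+\sum_{j\le n+1}\sum_i\alpha_jG_{N_j,i}\rho\,dW^{j,i}.
\]
The noise and $Q(U,\rho)$ drop out of the $L^2$ estimate. Let $\Gamma_s=\|V\|_{s,1}+\|Z\|_{s,1}$. By \eqref{chi1}, $\int_0^T(\Gamma_1^2+\Gamma_{1/2}^4)\,dt=\OP(1)$. Apply \eqref{Q1} to $Q(\rho,Z)$ and $Q(Z,\chi)$, and \eqref{Q2} to $Q(\chi,V)$. This gives
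\[
\frac d{dt}\|\rho\|^2+\frac\mu2\|\nabla_h\rho\|^2\le C\Gamma_{1/2}\|\rho\|^{1/2}\|\rho\|_{1,0}^{3/2}+C\|\chi\|_{\hf,1}\big(\Gamma_1\|\rho\|^{1/2}\|\rho\|_{1,0}^{1/2}+\Gamma_{1/2}\|\rho\|_{1,0}\big).
\]
By Young's inequality,
\[
\frac d{dt}\|\rho\|^2+c\|\rho\|_{1,0}^2\le C\big(1+\Gamma_1^2+\Gamma_{1/2}^4\big)\|\rho\|^2+C\big(\Gamma_1+\Gamma_{1/2}^2\big)\|\chi\|_{\hf,1}^2 .
\]
The last term has time integral $\OP(N^{-\sigma})$, by \eqref{chi3} and the Cauchy--Schwarz inequality. Hence $\|\rho\|_{\cE_T^{0,0}}=\OP(N^{-\sigma/2})$, and
\begin{equation}\label{close}
\|U-V\|_{\cY_T^{0,0}}=\OP(N^{-\sigma/2}).
\end{equation}

\emph{Step 3: stronger norms.} Let $\tau$ be the first time at which $\int_0^t\|U-V\|_{\hf,1}^4$ reaches $1$, or $T$ if that comes first. Then $\int_0^\tau\|U\|_{\hf,1}^4\,dt=\OP(1)$, uniformly in $N$. Lemma~\ref{lem:conditional} for $U$ and Proposition~\ref{prop:finite} for $V$ give
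\begin{equation}\label{large}
\|U-V\|_{\cY_\tau^{0,m}}=\OP(1),\qquad\|U-V\|_{\cY_\tau^{\sigma,1}}=\OP(N^\sigma).
\end{equation}
Since $m\ge2$, interpolation with \eqref{close} shows that $\|U-V\|_{\cY_\tau^{0,1}}=\OP(N^{-\sigma/4})$. Thus $\Pb(\tau<T)\to0$ uniformly over $\fP$. Finally, \eqref{three}, \eqref{close} and \eqref{large} give
\[
\|U-V\|_{\cY_\tau^{\sigma',m'}}=\OP\big(N^{-3\theta\sigma/2+\theta\sigma}\big)=\OP\big(N^{-\sigma'/2}\big).\qedhere
\]
\end{proof}

\section{Infinitely many scales}\label{sec:infinite}

We now choose the frequencies. Let $A_n=\sum_{j>n}a_j^2$, so that $\mu_n=\kappa^2A_n$. Enumerate the rational triples $(\sigma,m,m')$ with $0<\sigma\le1$, $m\ge2$ and $1<m'<m$, and define $\sigma'$ by \eqref{indices}. Given $n\ge0$ and $N_1,\dots,N_n$, take any $N_{n+1}>N_n$ so large that
\begin{equation}\label{growth}
\log N_{n+1}\ge n\big(\log N_n+A_{n+1}^{-3}\big)
\end{equation}
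and
\begin{equation}\label{choice}
\Pb\Big(\|V^{n+1}-V^n\|_{\cY_{n+1}^{\sigma',m'}}>2^{-n}A_n\Big)\le2^{-n}\qquad\text{throughout }\fP(\sigma,m,n+1)
\end{equation}
for each of the first $n+1$ triples. This is possible by Proposition~\ref{prop:step}. The resulting sequence depends only on $(a_n)$, and it is fixed from now on.

\subsection{Uniqueness}
Only \eqref{growth} is used here. Let $\Pi_n$ be the multiplier with symbol $\psi(|k|/N_{n+1}^{1/2})$, where $\psi(r)=\min\{1,(2-r)_+\}$.

\begin{proposition}\label{prop:stability}
Fix $\kappa,L,\varepsilon>0$ and $s\in(\hf,1)$, and put $\gamma=(2s-1)/4$. There is $n_*$ with the following property. Let $U,U'\in L^4(0,\tau;\Hb^{s,1})$ be solutions of \eqref{ito} on $[0,\tau]$, with data $U_0,U_0'\in H$ and viscosities $\nu,\nu'\in[0,1]$. Set $\Gamma=1+\|U\|_{s,1}+\|U'\|_{s,1}$. Then, for all $n\ge n_*$ and $x>0$,
\begin{equation}\label{stability}
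\begin{split}
\Pb\Big(\sup_{t\le\tau}\|\Pi_n(U-U')\|^2>x\Big)\le{}&\Pb\Big(\int_0^\tau\Gamma^4\,dt>L\Big)\\
&+\frac{N_n^\varepsilon}{x}\Big(\|U_0-U_0'\|^2+N_{n+1}^{-\gamma/2}+N_{n+1}|\nu-\nu'|\Big).
\end{split}
\end{equation}
In particular, two solutions with the same datum and viscosity coincide almost surely.
\end{proposition}

\begin{proof}
Write $\delta=U-U'$, $K=N_{n+1}^{1/2}$, $\Pi=\Pi_n$ and $\lambda=\Pi^2$. Let $n$ be so large that $N_n\le K$ and $\mu_n\le1$. The constants below do not depend on $n$. The process $\Pi\delta$ lies in $L^2_tH^1$, its drift lies in $L^2_tH^{-1}$, and its noise coefficients lie in $L^2_t\ell^2L^2$. After localization, It\^o's formula for the squared norm \cite[Theorem 4.2.5]{PR} gives
\[
d\|\Pi\delta\|^2=\Big(2\la\nu\Delta U-\nu'\Delta U',\lambda\delta\ra+\sum_{j\ge1}\alpha_j^2I_{N_j}(\lambda,\delta)-2\la Q(U,U)-Q(U',U'),\lambda\delta\ra\Big)dt+dM .
\]
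The first term is at most $2|\nu-\nu'|\|\nabla\Pi U'\|\|\nabla\Pi\delta\|\le CK^2|\nu-\nu'|\Gamma^2$.

Let $j\le n$. The bracket in \eqref{jump} is bounded by $CN_n/K$ and vanishes unless $|k|\le CK$. In that range $r_l\le CK^{2-2s}\la k\ra^{2s}$. Hence
\[
|I_{N_j}(\lambda,\delta)|\le CN_nK^{1-2s}\Gamma^2=CN_nK^{-4\gamma}\Gamma^2 .
\]
Let $j>n$. By \eqref{eddy}, the symbol of $S_{N_j}$ is at most $-\frac18|k|^2$ on $\{|k|\le2K\}$ when $n$ is large. In \eqref{gain}, only terms with $|k+l|\le2K$ contribute, and for them $r_l\le2K^2$ and $|k|\ge N_{n+1}=K^2$. Thus
\[
\sum_{j>n}\alpha_j^2I_{N_j}(\lambda,\delta)\le-\frac{\mu_n}4\|\nabla_h\Pi\delta\|^2+CK^{2-4s}\Gamma^2,\qquad K^{2-4s}=K^{-8\gamma}.
\]

For the nonlinear term, introduce
\[
e(U)=\Pi Q(U,U)-Q(\Pi U,\Pi U)=(\Pi-1)Q(U,U)+Q(U-\Pi U,U)+Q(\Pi U,U-\Pi U).
\]
Use \eqref{Q3} with exponent $s$ for the first term, and with exponent $s-\gamma>\hf$ for the other two. This gives $\|e(U)\|_{-1,0}\le CK^{-\gamma}\Gamma^2$, and likewise for $U'$. Since $\la Q(\Pi U,\Pi\delta),\Pi\delta\ra=0$, we obtain from \eqref{Q1}
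\begin{align*}
2|\la Q(U,U)-Q(U',U'),\lambda\delta\ra|&=2\big|\la Q(\Pi\delta,\Pi U')+e(U)-e(U'),\Pi\delta\ra\big|\\
&\le C\Gamma\|\Pi\delta\|^{1/2}\|\Pi\delta\|_{1,0}^{3/2}+CK^{-\gamma}\Gamma^2\|\Pi\delta\|_{1,0}\\
&\le\frac{\mu_n}4\|\Pi\delta\|_{1,0}^2+C\mu_n^{-3}\Gamma^4\|\Pi\delta\|^2+C\mu_n^{-1}K^{-2\gamma}\Gamma^4 .
\end{align*}
Altogether,
\[
d\|\Pi\delta\|^2\le C\mu_n^{-3}\Gamma^4\|\Pi\delta\|^2\,dt+C\Gamma^4\big(\mu_n^{-1}N_nN_{n+1}^{-\gamma}+N_{n+1}|\nu-\nu'|\big)dt+dM .
\]
By \eqref{growth}, $\log N_n=o(\log N_{n+1})$ and $\mu_n^{-3}=o(\log N_n)$. For large $n$ we therefore have $N_n\le N_{n+1}^{\gamma/2}$ and $C(1+L)\mu_n^{-1}\exp(CL\mu_n^{-3})\le N_n^\varepsilon$. Lemma~\ref{lem:gronwall} now gives \eqref{stability}.

If $U_0=U_0'$ and $\nu=\nu'$, let first $n\to\infty$ and then $L\to\infty$. We find that $\sup_t\|\Pi_n\delta\|\to0$ in probability, so $\delta=0$.
\end{proof}

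\subsection{Global existence and the inviscid limit}

\begin{theorem}\label{thm:global}
Let $\kappa>0$, $\sigma>0$, $m\ge2$ and $1\le m'<m$. There is $\sigma_*>0$, depending only on $(\sigma,m,m')$, such that the following holds.
\begin{itemize}
\item[(i)] For every $V_0\in\Hb^{\sigma,m}$ and $\nu\in[0,1]$, equation \eqref{ito} has a global solution $V$. Almost surely, $V\in\cY_T^{\sigma_*,m'}$ for all $T$. Every solution in the sense of Definition~\ref{def}, with the same datum and viscosity, coincides with $V$ on its interval of existence.
\item[(ii)] Suppose that $V_{0,j}\to V_0$ in $L^2$, with the $V_{0,j}$ bounded in $\Hb^{\sigma,m}$, and that $\nu_j\to\nu$ in $[0,1]$. Then the corresponding solutions converge in probability in $\cY_T^{\sigma_*,m'}$, for every $T$.
\item[(iii)] For every $\beta<1$ and $R,T>0$,
\[
\lim_{d\to0}\ \sup\ \Pb\Big(\sup_{t\le T}\|V(t)-V'(t)\|>d^\beta\Big)=0 .
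\]
The outer supremum is over all pairs of solutions with a common viscosity $\nu\in[0,1]$ whose data have $\Hb^{\sigma,m}$ norm at most $R$ and satisfy $\|V_0-V_0'\|\le d$.
\end{itemize}
\end{theorem}

\begin{proof}
Uniqueness was proved in Proposition~\ref{prop:stability}. By decreasing $\sigma$ and $m$ and increasing $m'$, we may assume that $(\sigma,m,m')$ is one of the enumerated triples. It then suffices to prove (i) and (ii) in $\cY_T^{\sigma'',m''}$ for all $0<\sigma''<\sigma'$ and $1\le m''<m'$. Fix $R\ge\max(\kappa,\kappa^{-1})$ and let $T=R$.

\emph{Step 1: smooth data and $\nu>0$.} For all large $n$, \eqref{choice} applies to our triple, and $\fP(\sigma,m,R)\subset\fP(\sigma,m,n+1)$. By the Borel--Cantelli lemma, $V^n$ converges almost surely in $\cY_T^{\sigma',m'}$ to an adapted process $V$. Since $A_n$ decreases,
\begin{equation}\label{tail}
\Pb\Big(\|V-V^n\|_{\cY_T^{\sigma',m'}}>2^{1-n}A_n\Big)\le2^{1-n}
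\end{equation}
for all large $n$, throughout $\fP(\sigma,m,R)$. For each fixed $n$, Proposition~\ref{prop:finite} and \eqref{three} bound $V^n$ in probability in the same norm. Therefore
\begin{equation}\label{tight}
\|V\|_{\cY_T^{\sigma',m'}}=\OP(1)\qquad\text{over }\fP(\sigma,m,R).
\end{equation}
We can pass to the limit in \eqref{En}. The nonlinear term converges in $L^2(0,T;H^{-1})$ by \eqref{Q3} with $s=\hf+\sigma'$. The linear drift converges in $C([0,T];H^{-2})$ because $\mu_n\to0$. The stochastic integrals converge in probability in $C([0,T];H^{-1})$ because $\sum\alpha_j^2<\infty$. Thus $V$ solves \eqref{ito}.

\emph{Step 2: general data and $\nu\ge0$.} Consider any sequence of solutions $V_j$ that satisfy \eqref{tight} uniformly in $j$, whose data converge in $L^2$ and whose viscosities converge. Apply \eqref{stability} with $s=\hf+\sigma'$ to $V_j$ and $V_{j'}$, together with
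\begin{equation}\label{high}
\|(1-\Pi_n)f\|\le N_{n+1}^{-\sigma'/2}\|f\|_{\sigma',0}.
\end{equation}
Let $j,j'\to\infty$, then $n\to\infty$, and then $L\to\infty$. We see that $(V_j)$ is Cauchy in probability in $C([0,T];L^2)$. By interpolation with \eqref{tight}, it is Cauchy in probability in $\cY_T^{\sigma'',m''}$. As in Step 1, the limit solves \eqref{ito} with the limiting datum and viscosity. By lower semicontinuity, it obeys the same bound \eqref{tight}.

Taking Fourier truncations of $V_0$ and positive viscosities $\nu_j\to\nu$, we obtain a solution on $[0,T]$. It satisfies \eqref{tight} uniformly over $\|V_0\|_{\sigma,m}\le R$ and $\nu\in[0,1]$. Since $R$ is arbitrarily large and solutions are unique, (i) follows. The same argument, now applied to these solutions, proves (ii).

\emph{Step 3: H\"older dependence.} We have $\gamma=\sigma'/2$ in \eqref{stability}. Let $n$ be the least index with $N_{n+1}^{-\gamma/2}\le d^2$. Then $n\to\infty$ as $d\to0$, and $N_n<d^{-4/\gamma}$ for small $d$. By \eqref{high} and \eqref{tight},
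\[
\sup_{t\le T}\|(1-\Pi_n)(V-V')\|=\OP(d^4).
\]
Choose $\varepsilon<\gamma(1-\beta)/2$. For small $d$, \eqref{stability} gives
\[
\Pb\Big(\sup_{t\le T}\|\Pi_n(V-V')\|>\tfrac12d^\beta\Big)\le\Pb\Big(\int_0^T\Gamma^4\,dt>L\Big)+8\,d^{\,2-2\beta-4\varepsilon/\gamma}.
\]
Letting $d\to0$ and then $L\to\infty$ proves (iii).
\end{proof}

\subsection{Anomalous dissipation}
For $\nu>0$ the noise makes no contribution to the energy balance. Nevertheless, the energy is not conserved in the limit $\nu\to0$.

\begin{theorem}\label{thm:anomalous}
Let $\kappa>0$ and $V_0\in\Hb^{\sigma,m}$ with $\sigma>0$ and $m\ge2$, and let $V^\nu$ be the solution with viscosity $\nu$. For $\nu\in(0,1]$, almost surely,
\begin{equation}\label{balance}
\|V^\nu(t)\|^2+2\nu\int_0^t\|\nabla V^\nu\|^2\,dt'=\|V_0\|^2\qquad\text{for all }t\ge0 .
\end{equation}
If $V_0$ is not a function of $z$ alone, then for every $t>0$ the following limit exists in probability and is almost surely positive:
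\[
\lim_{\nu\to0}2\nu\int_0^t\|\nabla V^\nu\|^2\,dt'=\|V_0\|^2-\|V^\nu(t)\|^2\Big|_{\nu=0}.
\]
\end{theorem}

\begin{proof}
For $\nu>0$, \eqref{energy} and lower semicontinuity give $V^\nu\in L^2_{\rm loc}H^1$. By \eqref{Q3}, the drift in \eqref{ito} belongs to $L^2_{\rm loc}H^{-1}$, so It\^o's formula for the squared norm applies. The identities $I_N(1,f)=0$, $\la G_{N,i}f,f\ra=0$ and $\la Q(f,f),f\ra=0$ extend by density to $f\in H^1\cap\Hb^{s,1}$, $s>\hf$. This proves \eqref{balance}. The existence of the limit then follows from Theorem~\ref{thm:global}(ii).

To prove positivity, write $f^\circ=f-\int_{\T^2}f\,dx$. For parameters in $\fP$, \eqref{energy} and the Poincar\'e inequality give
\[
\|V^n(t)\|^2+\frac{\mu_n}2\int_0^t\|(V^n)^\circ\|^2\,dt'\le\|V_0\|^2 .
\]
Let $V$ be the limit of $V^n$. By \eqref{tail}, with probability at least $1-2^{1-n}$,
\begin{equation}\label{loss}
\|V(t)\|^2+\frac{\mu_n}2\int_0^t\|V^\circ\|^2\,dt'\le\|V(0)\|^2+C2^{-n}\mu_n\qquad\text{for all }t\le T,
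\end{equation}
where $C$ depends only on $R$ and $(a_j)$. Condition \eqref{loss} defines a closed subset of $C([0,T];L^2)$. By Theorem~\ref{thm:global}(ii), the same probability bound therefore holds for the inviscid solution $V$ with datum $V_0$. By the Borel--Cantelli lemma, this solution almost surely satisfies \eqref{loss} for all large $n$.

If $V_0^\circ\ne0$, continuity in time gives $\int_0^t\|V^\circ\|^2>0$ for every $t>0$. Taking $n$ so large that $C2^{-n}<\hf\int_0^t\|V^\circ\|^2$, we conclude that $\|V(t)\|<\|V_0\|$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

An arbitrarily weak transport noise, fixed in advance, makes the three-dimensional inviscid PE globally well-posed with probability one and selects a unique inviscid limit. Two ingredients are responsible. Each tail of the noise acts on lower frequencies as a small horizontal viscosity, and the PE are globally regular for every positive horizontal viscosity. The second ingredient is a special feature of the hydrostatic model, so the argument does not extend to the three-dimensional Euler equations.

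The theorem gives global existence and uniqueness, but not horizontal smoothness: the solutions we construct are rough in $x$, while they keep almost all of their vertical regularity. The noise is continuous but not H\"older continuous, and we have not made the growth of $N_n$ explicit. Our method needs the eddy viscosity to decay more slowly than any power of the frequency. Whether almost sure global well-posedness holds for H\"older continuous Kraichnan noise, or for smooth transport noise, is not decided here.

\appendix
\section{Nonlinear estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
Since $w(u)$ is odd in $z$, we have $\widehat{w(u)}(k,0)=0$ and $\widehat{w(u)}(k,\eta)=-k\cdot\hat u/\eta$ for $\eta\ne0$. In particular, $\|w(u)\|_{s,m+1}\le C\|u\|_{s+1,m}$.

On $\T^2$, multiplication is bounded from $H^{s_1}\times H^{s_2}$ to $H^{s_1+s_2-1}$ whenever $s_1,s_2<1$ and $s_1+s_2>0$; see \cite[Chapter 2]{BCD}. Combining this with $H^1(\T)\subset L^\infty(\T)$ and the Leibniz rule in $z$, we get
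\begin{equation}\label{product}
\|fg\|_{s_1+s_2-1,0}\le C\|f\|_{s_1,1}\|g\|_{s_2,0},\qquad\|fg\|_{s_1+s_2-1,1}\le C\|f\|_{s_1,1}\|g\|_{s_2,1}.
\end{equation}
For \eqref{Q3}, use the first inequality with $(s_1,s_2)=(s-1,s)$ and $(f,g)=(\nabla_hv,u)$ or $(w(u),\partial_zv)$. For \eqref{Q4}, use the second with $(s_1,s_2)=(\hf,\sigma-\hf)$ and $(f,g)=(u,\nabla_hu)$ or $(\partial_zu,w(u))$.

The embeddings $H^{1/2}(\T^2)\subset L^4$ and $H^1(\T)\subset L^\infty$, applied to the functions with Fourier coefficients $|\hat f_i|$, give
\begin{equation}\label{trilinear}
\sum_{\zeta_1+\zeta_2+\zeta_3=0}|\hat f_1(\zeta_1)||\hat f_2(\zeta_2)||\hat f_3(\zeta_3)|\le C\prod_{i=1}^3\|f_i\|_{s_i,m_i}
\end{equation}
whenever $(s_i)$ is a permutation of $(\hf,\hf,0)$ and $(m_i)$ is a permutation of $(1,0,0)$. Moreover,
\begin{equation}\label{symbol}
|\la Q(u,v),\varphi\ra|\le\sum_{\zeta_1+\zeta_2+\zeta_3=0}\Big(|k_2|+\mathbf 1_{\eta_1\ne0}\frac{|k_1||\eta_2|}{|\eta_1|}\Big)|\hat u(\zeta_1)||\hat v(\zeta_2)||\hat\varphi(\zeta_3)| .
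\end{equation}
When applying \eqref{trilinear}, place the vertical derivative on $v$ in the first term. In the second term place it on $u$, where it is compensated by $|\eta_1|^{-1}$. Using $|k_2|\le|k_1|+|k_3|$ in the first term gives \eqref{Q1}. Using instead $|k_1|\le|k_2|+|k_3|$ in the second term gives \eqref{Q2}.

For \eqref{Q5}, subtract $\la Q(u,\la\partial_z\ra^mu),\la\partial_z\ra^mu\ra=0$. The symbol in \eqref{symbol} is then multiplied by
\[
\big|\la\eta_1+\eta_2\ra^m-\la\eta_2\ra^m\big|\la\eta_3\ra^m\le C|\eta_1|\big(\la\eta_1\ra+\la\eta_2\ra\big)^{m-1}\la\eta_3\ra^m .
\]
The product is at most $C(|k_1|+|k_2|)(\la\eta_1\ra^m+\la\eta_2\ra^m)\la\eta_3\ra^m$. By symmetry, it suffices to treat the term containing $\la\eta_1\ra^m$. Use $|k_1|+|k_2|\le2|k_1|+|k_3|$ and apply \eqref{trilinear} with the second factor measured in $H^{1/2,1}$.

Finally, $\la\zeta_1+\zeta_2\ra^{j-1}\le C(\la\zeta_1\ra^{j-1}+\la\zeta_2\ra^{j-1})$ and \eqref{trilinear} imply
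\[
\|fg\|_{H^{j-1}}\le C\big(\|f\|_{\hf,1}\|g\|_{H^{j-1/2}}+\|g\|_{\hf,1}\|f\|_{H^{j-1/2}}\big).
\]
Taking $(f,g)=(u,\nabla_hu)$ and $(w(u),\partial_zu)$ proves \eqref{Q6}.
\end{proof}

\end{document}
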